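# A structural Jordan–Hölder theorem for differential algebraic groups, and the Zilber dichotomy for regular types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cassidy and Singer proved that a strongly connected differential algebraic group has a subnormal series with almost simple factors, unique up to isogeny. We prove that the quotient of such a group by its centre is a direct product of linear groups over fields of constants of the same differential type as the group. Each Jordan–Hölder factor is either isogenous to an algebraic group over such a field or is modular, and all modular factors come from the centre. We deduce that every regular type in $\mathrm{DCF}_{0,m}$ is locally modular or nonorthogonal to the generic type of a definable field.

## 1. Introduction

Let $\mathbb U$ be a saturated differentially closed field of characteristic zero, with commuting derivations $\Delta=\{\delta_1,\dots,\delta_m\}$ and constants $C$. Groups, subgroups and homomorphisms are differential algebraic, or equivalently definable [P97]. They need not be linear.

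If $L$ is a $\mathbb U$-subspace of $\mathbb U\Delta$ closed under the Lie bracket, we call
$$K_L=\{x\in \mathbb U: Lx=0\}$$
a *field of constants*. Its differential type is $m-\dim L$.

We recall the terminology of [CS]. A group $G$ of differential type $\tau$ is *strongly connected* if $G/H$ has type $\tau$ for every proper subgroup $H$. It is *almost simple* if it is infinite and every proper normal subgroup has type $<\tau$. An *isogeny* of strongly connected groups is a surjective homomorphism whose kernel has smaller type.

### Previous results

The main theorem of Cassidy and Singer [CS, Theorem 2.27] says that a strongly connected group of type $\tau$ has a subnormal series of strongly connected subgroups whose factors are almost simple of type $\tau$. The factors are unique up to order and isogeny. We call this a *Jordan–Hölder series*. The best further results I know are the following.

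* **Noncommutative factors.** Modulo their centres these are simple algebraic groups over fields of constants ([C89] and [CS, Theorem 3.7] in the linear case). Freitag [F15] proved that they are perfect. Minchenko [Mi, Theorem 2 and Remark 5] proved that their centres are finite. Freitag [F14] also gave a superstable version of the Jordan–Hölder theorem.
* **Commutative factors.** In positive type, the linear ones are isogenous to subgroups of $\mathbb G_a(\mathbb U)$. Cassidy and Singer note that they have no general classification of these [CS, Remarks 3.6]. Süer [Su] classified the subgroups of type 1 and Lascar rank $\omega$ that are nonorthogonal to fields. He also proved that quotients of the solution group of the heat equation have locally modular generic type.
* **The Zilber dichotomy.** Moosa, Pillay and Scanlon [MPS] proved that a regular type that is not locally modular is nonorthogonal to the regular generic type of a subgroup of $\mathbb G_a(\mathbb U)$. This leaves open whether the subgroup can be taken to be a field. For types of Lascar rank one it can, by work of Hrushovski and Sokolović, Pillay and Ziegler [PZ], and León Sánchez [LS].

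### New results

Let $A\le\mathbb G_a(\mathbb U)$ be almost simple of type $\tau$. Call $A$ **modular** if the following holds for every field of definition $k$, every $n$, and every $a\in A^n$:

> There is a finite tuple $e$ in $k\langle a\rangle$, of differential type $<\tau$ over $k$, such that $a$ is generic over $k\langle e\rangle$ in a $k\langle e\rangle$-definable coset of a subgroup of $A^n$.

Thus every irreducible subvariety of $A^n$ is generically fibred in cosets over a base of smaller type.

**Theorem A.** *Let $G$ be strongly connected of type $\tau\geq1$, with centre $Z$.*

1. *There are distinct fields of constants $K_1,\dots,K_r$ of type $\tau$, with $r\ge0$, and strongly connected subgroups $G_i\le \mathrm{GL}_{n_i}(K_i)$ of type $\tau$, such that*
$$G/Z\;\cong\;G_1\times\dots\times G_r .$$
*The set of fields is determined by $G$. The preimages in $G$ of distinct $G_i$ commute.*

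2. *Every Jordan–Hölder factor of $G$ is of exactly one of the following kinds, where $K$ denotes a field of constants of type $\tau$.*
   * ***Simple:*** *noncommutative, and isogenous to $H(K)$ for a simple algebraic group $H$.*
   * ***Additive:*** *commutative of typical dimension $1$, and isogenous to $\mathbb G_a(K)$.*
   * ***Modular:*** *commutative of typical dimension $\ge2$, and isogenous to a modular subgroup of $\mathbb G_a(\mathbb U)$.*

3. *Let $Z^\flat$ be the strong identity component of $Z$ if $Z$ has type $\tau$, and the trivial group otherwise. Then $G$ has a Jordan–Hölder series through $Z^\flat$ in which every factor above $Z^\flat$ is simple or additive over one of $K_1,\dots,K_r$. Hence, in every Jordan–Hölder series of $G$, the modular factors are those of $Z^\flat$, up to order and isogeny.*

Part 1 gives an isomorphism, not merely an isogeny. For $\tau=m$ it is the known linearity of $G/Z$, and its analogue for $\tau=0$ follows from the adjoint action on a finite-dimensional Lie algebra over $C$. The new assertions are parts 1 and 3 and the modularity in part 2, in the whole range $0<\tau<m$. Modular factors exist in every such type and every typical dimension $\ge 2$ (§7).

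**Theorem B.** *Every regular type in $\mathrm{DCF}_{0,m}$ is locally modular or nonorthogonal to the generic type of a field of constants.*

Both theorems rest on a sum–product statement for linear differential equations. A *vector group* is a subgroup of some $\mathbb U^n$. A *bidifferential form* on a product $A\times B$ of vector groups is a finite sum of functions $P(x)Q(y)$, where $P$ and $Q$ are homogeneous linear differential polynomials.

**Theorem C.** *Let $A,B$ be strongly connected vector groups of type $\tau\ge1$. Let $b$ be a bidifferential form on $A\times B$ whose values lie in a subgroup of $\mathbb G_a(\mathbb U)$ of type $\le\tau$. Then $b$ is a finite sum*
$$b(x,y)=\sum_j c_j\,\alpha_j(x)\,\beta_j(y),$$
*where $c_j\in\mathbb U$, each $K_j$ is a field of constants of type $\tau$, and $\alpha_j:A\to K_j$ and $\beta_j:B\to K_j$ are homomorphisms.*

Our use of linearization follows [PZ] and [MPS]. Lemma 3.1 is an elementary form of algebraic microlocalization. The variation of weights in Proposition 3.4 borrows from Laurent's theory of slopes and from Gröbner deformations [SST].

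## 2. Preliminaries

### 2.1. Dimension

Fix $\tau\ge1$. Base fields $k$ are differential subfields of small cardinality. A group, or a tuple over $k$, is **thin** if its differential type is $<\tau$.

For objects of type $\le\tau$, let $\mu$ be the coefficient of $\binom{s+\tau}{\tau}$ in the Kolchin polynomial. So $\mu$ is the typical dimension in type $\tau$, and is $0$ for thin objects. It is additive in exact sequences of groups and in towers of differential fields [K73, K85, MPS].

We use these facts from [CS, §2.2].

* Finite products and nontrivial quotients of strongly connected groups of type $\tau$ are strongly connected of type $\tau$.
* The strong identity component of a group of type $\tau$ is strongly connected, has thin quotient, and contains every strongly connected subgroup of type $\tau$.
* Isogeny preserves $\mu$, commutativity and almost simplicity.

### 2.2. Vector groups and modules

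Let $D=\mathbb U[\Delta]$ be the ring of linear differential operators. Subgroups $A\le\mathbb U^n$ correspond bijectively to left submodules $\operatorname{Ann}(A)\subseteq D^n$. Homomorphisms of vector groups are given by linear differential operators [C72]. Thus
$$M(A)=D^n/\operatorname{Ann}(A)=\operatorname{Hom}(A,\mathbb U)$$
defines an exact anti-equivalence between vector groups and finitely generated $D$-modules.

The Kolchin polynomial of $A$ is the Hilbert polynomial of $M(A)$ for the order filtration. We write $\dim M$ for the degree of this polynomial and use $\mu$ for modules too.

A nonzero module is *pure* if all its nonzero submodules have the same dimension. It is *critical* if all its proper quotients have smaller dimension. So $A$ is strongly connected exactly when $M(A)$ is pure, and almost simple exactly when $M(A)$ is critical.

Tensor products are over $\mathbb U$, with derivations acting by the Leibniz rule. The module $M(A)\otimes M(B)$ is the module of bidifferential forms on $A\times B$, with $D$ acting on their values.

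### 2.3. Characteristic varieties

A *weighting* is a commuting basis of $\mathbb U\Delta$ together with a positive integer weight for each member. It defines a filtration of $D$ for which $S=\operatorname{gr}D$ is a commutative weighted polynomial ring in $m$ variables over $\mathbb U$. Weights all equal to $1$ give the order filtration.

For a finitely generated module $M$, let $\operatorname{Ch}(M)\subseteq\mathbb U^m$ be the support of $\operatorname{gr}M$ for a good filtration. It depends on the weighting but not on the good filtration. It has dimension $\dim M$ for every weighting. In a short exact sequence, the variety of the middle term is the union of the other two. We use two published theorems.

**Björk's theorem** ([Bj, A:IV.4.10–4.11]; see also [BVWZ, Proposition 4.4.1]). *For any weighting, a pure module of dimension $\tau$ has a good filtration such that every associated prime of $\operatorname{gr}M$ has dimension $\tau$.*

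These sources express purity through the grade, which here equals $m-\dim M$. In particular, all components of $\operatorname{Ch}(M)$ have dimension $\tau$.

**Gabber's theorem** [Ga]. *For the order filtration, the radical ideal of $\operatorname{Ch}(M)$ is closed under the Poisson bracket.*

On $S_1=\mathbb U\Delta$ the Poisson bracket is the Lie bracket. So if $\operatorname{Ch}(M)$ is a linear subspace $L^\perp$, with $L\subseteq\mathbb U\Delta$, then $L$ is closed under the Lie bracket.

### 2.4. Fields of constants

Let $L\subseteq\mathbb U\Delta$ be a subspace closed under the bracket. It has a commuting basis, which extends to a commuting basis of $\mathbb U\Delta$. Moreover $\mathbb U$ is differentially closed for the commuting basis of $L$ [K85, Chapter 0, §5].

We have $M(K_L)=D/DL$, whose associated graded module is the domain $S/(L)$. Hence $K_L$ is almost simple of typical dimension $1$, and $\operatorname{Ch}(D/DL)=L^\perp$.

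An element of a module is *$L$-horizontal* if $L$ kills it. The $L$-horizontal elements of $M(A)$ are the homomorphisms $A\to K_L$.

A module is *$L$-finite* if it is a union of finite-dimensional $L$-stable $\mathbb U$-subspaces. This property passes to subquotients. Integrable linear systems have fundamental matrices over $\mathbb U$, so a module is $L$-finite exactly when its $L$-horizontal elements span it over $\mathbb U$. The module $D/DL$ is $L$-finite, since the monomials in the complementary commuting derivations are horizontal.

### 2.5. Tangent spaces

For a finite tuple $a$, put
$$T(a/k)=\{\partial a:\ \partial:k\langle a\rangle\to\mathbb U\text{ is a $k$-derivation commuting with }\Delta\}.$$
This is the Kolchin tangent space at $a$ of the locus of $a$ over $k$. It is a vector group defined over $k\langle a\rangle$, with module $\mathbb U\otimes_{k\langle a\rangle}\Omega_{k\langle a\rangle/k}$. Kähler differentials in characteristic zero give the following standard facts [Jo, K85, MPS].

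* **(T1)** $T(a/k)$ has the same Kolchin polynomial as $a$ over $k$.
* **(T2)** If $\varphi$ is differential rational over $k$ and defined at $a$, then $d\varphi_a$ maps $T(a/k)$ onto $T(\varphi(a)/k)$.

Every connected group $G$ embeds in an algebraic group ([P97]; see [PPR] for several derivations). Its Lie algebra $\mathfrak g$ is then a vector group, closed under the bracket and under $\operatorname{Ad}G$. The tangent space at $x$ is $x\mathfrak g$ [C72; K85, Chapter VIII]. By (T1), $\mathfrak g$ has the same type as $G$. By (T2), a surjective homomorphism is surjective on Lie algebras.

Put $\operatorname{Ch}(G)=\operatorname{Ch}(M(\mathfrak g))$, for the order filtration. Its dimension is the type of $G$. It can only shrink on passing to a subgroup or quotient, and it takes products to unions. Also
$$\operatorname{Ch}(\mathrm{GL}_n(K_L))=L^\perp .$$

## 3. Proof of Theorem C

In Lemmas 3.1–3.3 we fix an arbitrary weighting. All filtrations are increasing, exhaustive, indexed by $\mathbb Z$, and compatible with the filtration of $D$.

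### Isolating one component

**Lemma 3.1.** *Let $M$ be finitely generated with $\dim M\le\tau$. Let $\mathfrak p\subset S$ be a homogeneous prime of dimension $\tau$. There is a submodule $M(\mathfrak p)$ such that:*

1. *$V(\mathfrak p)\not\subseteq\operatorname{Ch}(M(\mathfrak p))$;*
2. *$M^{\mathfrak p}=M/M(\mathfrak p)$ has a separated filtration whose graded module $X$ is killed by a power of $\mathfrak p$, and every element of $S\setminus\mathfrak p$ acts injectively on $X$.*

*Proof.* Let $R=\bigoplus_s F_sD\,h^s$ be the Rees ring, so that $R/hR=S$. Choose a good filtration $F$ of $M$, and put
$$\Lambda=\bigoplus_s F_sM\,h^s\subseteq M[h^{\pm1}].$$

Call a graded $R$-module *negligible* if each of its graded subquotients killed by $h$ has zero localization at $\mathfrak p$, as an $S$-module. This class is closed under graded submodules, quotients, extensions and sums. Let $\Theta=\Lambda'/\Lambda$ be the largest negligible submodule of $M[h^{\pm1}]/\Lambda$. Then $M[h^{\pm1}]/\Lambda'$ has no nonzero negligible submodule.

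Define $F'_sM=\{v:vh^s\in\Lambda'\}$. The graded module of $F'$ is $X=\Lambda'/h\Lambda'$. Up to a shift this is the submodule $h^{-1}\Lambda'/\Lambda'$ of $M[h^{\pm1}]/\Lambda'$. So for nonzero homogeneous $x\in X$, the module $Sx$ is not negligible. That is,
$$\operatorname{Ann}_S(x)\subseteq\mathfrak p. \tag{1}$$

The snake lemma for multiplication by $h$ gives an exact sequence
$$0\to\ker(h|_\Theta)\to\operatorname{gr}^FM\to X\to\Theta/h\Theta\to0 .$$
Its outer terms vanish at $\mathfrak p$, so
$$(\operatorname{gr}^FM)_{\mathfrak p}\xrightarrow{\ \sim\ }X_{\mathfrak p}. \tag{2}$$

Since $\dim M\le\tau$, the left side of (2) is killed by some power $\mathfrak p^\nu$. By (1), $\mathfrak p^\nu X=0$. Associated primes of a graded module are annihilators of homogeneous elements, so $X$ has no associated prime other than $\mathfrak p$. Hence elements outside $\mathfrak p$ act injectively on $X$.

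Put $M(\mathfrak p)=\bigcap_sF'_sM$. This is a $D$-submodule. The filtration induced by $F'$ on the quotient is separated and has graded module $X$.

Finally, give $M(\mathfrak p)$ the good filtration induced by $F$. Its graded module is a submodule of $\operatorname{gr}^FM$ that maps to zero in $X$. By (2) it vanishes at $\mathfrak p$. ∎

### Characteristic varieties add under tensor products

**Lemma 3.2.** *Let $M^{\mathfrak p}$ and $N^{\mathfrak q}$ be as in Lemma 3.1. If $0\ne b\in M^{\mathfrak p}\otimes N^{\mathfrak q}$, then*
$$V(\mathfrak p)+V(\mathfrak q)\subseteq\operatorname{Ch}(Db).$$

*Proof.* Let $X$ and $Y$ be the two graded modules. The filtrations are separated, so every finite-dimensional subspace has a basis with linearly independent symbols. It follows that the tensor product filtration has graded module $X\otimes Y$, and that $b$ has a nonzero symbol $z\in X\otimes Y$.

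By the Leibniz rule, $f(\xi)\in S$ acts on $X\otimes Y$ as the element $f(\xi+\xi')$ of $S\otimes S=\mathbb U[\xi,\xi']$.

The submodules $\{x:\mathfrak p^ix=0\}$ form a finite filtration of $X$. Its factors are torsion-free over $S/\mathfrak p$, by Lemma 3.1(2), so they embed in vector spaces over $\operatorname{Frac}(S/\mathfrak p)$. The same holds for $Y$ and $\mathfrak q$. Hence $X\otimes Y$ has a finite filtration by $S\otimes S$-submodules whose factors embed in free modules over
$$\operatorname{Frac}(S/\mathfrak p)\otimes\operatorname{Frac}(S/\mathfrak q).$$
This ring is a domain, since $\mathbb U$ is algebraically closed. Therefore $f$ acts injectively on $X\otimes Y$ unless it vanishes on $V(\mathfrak p)+V(\mathfrak q)$.

If $Pb=0$, the symbol of $P$ kills $z$, so it vanishes on $V(\mathfrak p)+V(\mathfrak q)$. These symbols define $\operatorname{Ch}(Db)$. ∎

For $b\in M\otimes N$, let $M_b\subseteq M$ be the $D$-submodule generated by the contractions $(1\otimes\lambda)b$, where $\lambda$ runs over the $\mathbb U$-linear forms on $N$. Define $N_b$ symmetrically. Then $b\in M_b\otimes N_b$.

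**Lemma 3.3.** *Let $M,N$ be pure of dimension $\tau$, and let $b\in M\otimes N$ satisfy $\dim Db\le\tau$. Then $b$ is a finite sum $\sum b_i$ in $M\otimes N$ with*
$$\dim Db_i\le\tau,\qquad M_b=\sum_i M_{b_i},\qquad \operatorname{Ch}(M_{b_i})=\operatorname{Ch}(N_{b_i})=V_i,$$
*where each $V_i$ is a linear subspace of dimension $\tau$. In particular, the characteristic variety of every nonzero submodule of $M_b$ is a finite union of linear subspaces.*

*Proof.* Let $\mathfrak p,\mathfrak q$ range over the primes of the components of $\operatorname{Ch}(M)\cup\operatorname{Ch}(N)$. By Lemma 3.1(1), the kernel of $M\to\bigoplus M^{\mathfrak p}$ has dimension $<\tau$. By purity it is zero. So we may regard
$$M\subseteq\bigoplus M^{\mathfrak p},\qquad N\subseteq\bigoplus N^{\mathfrak q}.$$

Let $b_{\mathfrak{pq}}$ be the component of $b$ in $M^{\mathfrak p}\otimes N^{\mathfrak q}$. The module $Db_{\mathfrak{pq}}$ is a quotient of $Db$, so it has dimension $\le\tau$.

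Suppose $b_{\mathfrak{pq}}\neq0$. By Lemma 3.2, the closure of $V(\mathfrak p)+V(\mathfrak q)$ has dimension $\le\tau$. It is irreducible, and it contains both summands because both contain $0$. Hence $\mathfrak p=\mathfrak q$, and $V(\mathfrak p)$ is closed under addition. Being Zariski closed in characteristic zero, $V(\mathfrak p)$ then contains the line spanned by each of its points. So it is a linear subspace.

Write each nonzero $b_{\mathfrak{pp}}$ as $\sum_jx_{\mathfrak pj}\otimes y_{\mathfrak pj}$ with as few terms as possible. The elements $x_{\mathfrak pj}$, for all $\mathfrak p$ and $j$ together, are linearly independent. So are the $y_{\mathfrak pj}$. These two families therefore span the two spaces of contractions of $b$. In particular they lie in $M$ and $N$. Thus $b_{\mathfrak{pp}}\in M\otimes N$ and $M_b=\sum M_{b_{\mathfrak{pp}}}$.

The pure module $M_{b_{\mathfrak{pp}}}$ lies in $M(\mathfrak q)$ for all $\mathfrak q\ne\mathfrak p$. Its characteristic variety is a union of components of $\operatorname{Ch}(M)$, so it equals $V(\mathfrak p)$. The same argument applies to $N$.

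For the last assertion, a nonzero submodule of $M_b$ is pure of dimension $\tau$. Its characteristic variety is therefore a union of components of $\operatorname{Ch}(M_b)=\bigcup V_i$. ∎

### Varying the weights

A linear characteristic variety does not by itself produce a homomorphism to a field, as the heat equation shows. We now use the fact that Lemma 3.3 holds for every weighting.

**Proposition 3.4.** *Let $E=D/I$ be pure of dimension $\tau$. Assume that:*

* *for the order filtration, $\operatorname{Ch}(E)$ is a single linear subspace $L^\perp$;*
* *for every weighting, $\operatorname{Ch}(E)$ is a finite union of linear subspaces.*

*Then $L$ is closed under the bracket, and $E$ is $L$-finite.*

*Proof.* Gabber's theorem gives the first assertion. If $L=0$ the second is trivial. Otherwise choose a commuting basis $\partial_1,\dots,\partial_{m-\tau},\epsilon_1,\dots,\epsilon_\tau$ of $\mathbb U\Delta$ in which the $\partial_i$ span $L$. Denote the corresponding symbols by $\xi_i$ and $\eta_j$.

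For real $\rho\ge1$, give each $\partial_i$ weight $1$ and each $\epsilon_j$ weight $\rho$. Let $J_\rho\subseteq\mathbb U[\xi,\eta]$ be the ideal generated by the initial forms $\operatorname{in}_\rho(P)$ for $P\in I$. Thus $\sqrt{J_1}=(\xi)$. Below, "bihomogeneous" refers to the degrees in $\xi$ and in $\eta$.

*Step 1: every $\sqrt{J_\rho}$ is bihomogeneous.*

This is clear for $\rho=1$. For irrational $\rho$, every initial form is bihomogeneous.

For rational $\rho>1$, rescale the weights to integers. The components of $V(J_\rho)$ are linear by hypothesis, and they are stable under the weighted action of $\mathbb G_m$. The two weights are distinct, so each component is the direct sum of its intersections with the two weight spaces. It is therefore stable under scaling $\xi$ and $\eta$ separately.

*Step 2: $\sqrt{J_\rho}$ is locally constant in $\rho$.*

Fix $\rho_0\ge1$ and finitely many bihomogeneous generators $g$ of $\sqrt{J_{\rho_0}}$. For each of them, some power $g^\nu$ equals $\operatorname{in}_{\rho_0}(P)$ with $P\in I$. For $\rho$ near $\rho_0$ we still have $\operatorname{in}_\rho(P)=g^\nu$. So $\sqrt{J_{\rho_0}}\subseteq\sqrt{J_\rho}$.

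For the other inclusion, fix a sign $\pm$. Let $\prec_\rho$ be the monomial order that compares first the $\rho$-weight, then $\pm\deg_\eta$, and then uses the lexicographic order. Let $P_1,\dots,P_t$ be a Gröbner basis of $I$ for $\prec_{\rho_0}$.

Take $\rho=\rho_0\pm\varepsilon\ge1$ with $\varepsilon>0$ small. On the finitely many monomials of the $P_j$, comparing $\rho$-weights amounts to comparing $\rho_0$-weights and then $\pm\deg_\eta$. This has two consequences.

* $\operatorname{in}_\rho(P_j)$ is a bihomogeneous component of $\operatorname{in}_{\rho_0}(P_j)$. By Step 1 it lies in $\sqrt{J_{\rho_0}}$.
* $P_j$ has the same leading monomial for $\prec_\rho$ as for $\prec_{\rho_0}$.

So the leading monomial ideal of $I$ for $\prec_{\rho_0}$ is contained in the one for $\prec_\rho$. For either order, the monomials outside this ideal form a basis of $D/I$. The two ideals are therefore equal, and the $P_j$ form a Gröbner basis for $\prec_\rho$ too. By the division algorithm, the forms $\operatorname{in}_\rho(P_j)$ generate $J_\rho$. Hence $J_\rho\subseteq\sqrt{J_{\rho_0}}$.

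Since $[1,\infty)$ is connected, we conclude that
$$\sqrt{J_\rho}=(\xi)\qquad\text{for all }\rho\ge1. \tag{3}$$

*Step 3: a gap in the filtration.*

By (3) for $\rho=1$, the module $E$ is finitely generated over $D'=\mathbb U[\epsilon_1,\dots,\epsilon_\tau]$, say by $\ell$ elements. As $D'$ is a Noetherian domain, any $\ell+1$ elements of $E$ are $D'$-linearly dependent.

Fix an integer $\rho>\ell$. By Björk's theorem and (3), $E$ has a good filtration $F$ for the weights $(1,\rho)$ such that $(\xi)$ is the only associated prime of $\operatorname{gr}E$. So nonzero polynomials in $\eta$ act injectively on $\operatorname{gr}E$.

Multiplication by a nonzero element of $D'$ therefore preserves the filtration degree modulo $\rho$ of any nonzero element of $E$. It follows that nonzero elements whose degrees are distinct modulo $\rho$ are $D'$-linearly independent.

Since $\rho>\ell$, some residue class is missed: $F_{s+1}E=F_sE$ for all $s$ in one class modulo $\rho$. For these $s$,
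$$L\,F_sE\subseteq F_{s+1}E=F_sE .$$
These finite-dimensional spaces exhaust $E$. ∎

**Proof of Theorem C.** The modules $M=M(A)$ and $N=M(B)$ are pure of dimension $\tau$. If $b$ takes its values in a group $A'\le\mathbb U$ of type $\le\tau$, then $\operatorname{Ann}(A')$ kills $b$. So $\dim Db\le\tau$.

By Lemma 3.3 for the order filtration, we may assume that
$$\operatorname{Ch}(M_b)=\operatorname{Ch}(N_b)=L^\perp$$
is linear of dimension $\tau$. By Lemma 3.3 for all other weightings, every nonzero cyclic submodule of $M_b$ or $N_b$ satisfies the hypotheses of Proposition 3.4.

Thus $L$ is closed under the bracket, and $M_b$ and $N_b$ are $L$-finite. They are spanned over $\mathbb U$ by homomorphisms to $K_L$. Since $b\in M_b\otimes N_b$, the theorem follows. ∎

## 4. The quotient by the centre

We prove Theorem A(1). Embed $G$ in an algebraic group, and identify the Lie algebra of that algebraic group with $\mathbb U^n$.

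The Lie algebra $\mathfrak g$ of $G$ need not be strongly connected, so we work with its strong identity component $\mathfrak g_0$. It has type $\tau$ and is stable under every endomorphism of the vector group $\mathfrak g$. In particular it is stable under $\operatorname{Ad}G$ and closed under the bracket.

**Lemma 4.1.** *Let $\varphi$ be a differential morphism from $G$ to an algebraic variety, whose nonempty fibres are the left cosets of a subgroup $G'$. If $d\varphi_x(x\mathfrak g_0)=0$ for all $x\in G$, then $G'=G$.*

*Proof.* Take $x$ generic over a field of definition $k$. By (T2), $T(\varphi(x)/k)$ is a quotient of $\mathfrak g/\mathfrak g_0$. By (T1), $\varphi(x)$ is thin over $k$. It is interdefinable with the generic point $xG'$ of $G/G'$. Strong connectedness gives $G'=G$. ∎

*Step 1: the kernel of the action of $G$ on $\mathfrak g_0$ is $Z$.*

The centre acts trivially. Conversely, suppose that $\operatorname{Ad}z$ is trivial on $\mathfrak g_0$, and put $\varphi(x)=xzx^{-1}$. For $u\in\mathfrak g_0$,
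$$d\varphi_1(u)=(u-\operatorname{Ad}(z)u)z=0 .$$
By equivariance, $d\varphi_x(x\mathfrak g_0)=0$ for all $x$. Lemma 4.1 shows that the centralizer of $z$ is $G$.

*Step 2: the fields.*

Let $M=M(\mathfrak g_0)$. It is pure and is generated by the coordinate functions $f_1,\dots,f_n$. The group $G$ acts on $M$ by $D$-linear automorphisms:
$$(xf)(v)=f(\operatorname{Ad}(x^{-1})v).$$
This action preserves each finite-dimensional piece $F_sM$ of the order filtration. Its matrix entries there are differential polynomials in the entries of $\operatorname{Ad}(x^{-1})$. Its differential is given by $(uf)(v)=-f([u,v])$.

The form $(u,v)\mapsto -f_l([u,v])$ on $\mathfrak g_0\times\mathfrak g_0$ takes its values in $f_l(\mathfrak g_0)$, which has type $\le\tau$. Apply Theorem C for each $l$. We obtain distinct fields $K_i=K_{L_i}$ of type $\tau$ and finite sums
$$uf_l=\sum_{i,j}c_{lij}\,\alpha_{lij}(u)\,\beta_{lij}\qquad(u\in\mathfrak g_0), \tag{4}$$
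where $c_{lij}\in\mathbb U$, $\alpha_{lij}(u)\in K_i$, and $\beta_{lij}\in M$ is $L_i$-horizontal.

Choose $s\geq 0$ such that $F_sM$ contains all the $\beta_{lij}$. Put
$$N_i=\{\beta\in F_sM:\beta(\mathfrak g_0)\subseteq K_i\},\qquad W_i=\sum_{l,j}c_{lij}N_i .$$
Horizontal elements that are independent over $K_i$ are independent over $\mathbb U$, as one sees by applying $L_i$ to a shortest normalized relation. So $N_i$ and $W_i$ are finite-dimensional $K_i$-spaces. They are definable and $G$-stable, and $G$ acts on them $K_i$-linearly.

The sum $W=\sum W_i$ is direct. Indeed, $DW_i$ is a sum of quotients of $D/DL_i$, so $\operatorname{Ch}(DW_i)\subseteq L_i^\perp$. The characteristic variety of $DW_i\cap\sum_{j\ne i}DW_j$ therefore lies in
$$L_i^\perp\cap\bigcup_{j\ne i}L_j^\perp, \tag{5}$$
which has dimension $<\tau$. By purity this intersection of modules is zero.

*Step 3: passing from the Lie algebra to the group.*

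Choose a linear differential map $\pi$ from the finite-dimensional space $F_sM$ to some $\mathbb U^t$, with kernel $W$. Put $\varphi(x)=\pi(xf_l)$. Its fibres are the left cosets of the stabilizer of $f_l+W$.

By (4), $uf_l\in W$ for $u\in\mathfrak g_0$. Hence
$$d\varphi_x(xu)=\pi\bigl(x(uf_l)\bigr)=0 .$$
By Lemma 4.1, $xf_l-f_l\in W$ for all $x\in G$.

Write $xf_l-f_l=\sum_i\gamma_{il}(x)$ with $\gamma_{il}(x)\in W_i$. As the sum is direct, each $\gamma_{il}$ is definable and satisfies
$$\gamma_{il}(xy)=\gamma_{il}(x)+x\gamma_{il}(y).$$
We obtain definable $K_i$-linear representations $\psi_i$ of $G$ on $W_i\oplus K_i^n$:
$$\psi_i(x)(\beta,\lambda)=\Bigl(x\beta+\sum_l\lambda_l\gamma_{il}(x),\ \lambda\Bigr).$$
An element lies in all their kernels exactly when it fixes every $f_l$, that is, when it acts trivially on $\mathfrak g_0$. By Step 1, $G/Z$ is isomorphic to a subgroup $\Gamma\le\prod G_i$, where $G_i=\psi_i(G)\le\mathrm{GL}_{n_i}(K_i)$.

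Discard the trivial $G_i$. The others are strongly connected of type $\tau$, so $\operatorname{Ch}(G_i)=L_i^\perp$.

*Step 4: the product is direct.*

By Goursat's lemma, $G_i/(\Gamma\cap G_i)$ is also a quotient of the projection of $\Gamma$ to $\prod_{j\ne i}G_j$. Its characteristic variety lies in (5), so it is thin. As a quotient of $G$, it must be trivial.

Hence $\Gamma=\prod G_i$. The equality $\operatorname{Ch}(G/Z)=\bigcup L_i^\perp$ shows that $G$ determines the fields.

*Step 5: the preimages commute.*

For $i\ne j$, the commutator in $G$ induces a map $\kappa:G_i\times G_j\to Z$ that is a homomorphism in each variable.

A finite product of subgroups $\kappa(G_i,y)$ is a quotient of a power of $G_i$. It is therefore trivial or strongly connected of type $\tau$. Choose such a product $Z'$ with $\mu(Z')$ maximal. Then $Z'$ has thin index in each $Z'\kappa(G_i,y)$, so it equals that group. Thus $Z'$ is the group generated by all values of $\kappa$.

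By symmetry, $Z'$ is also a quotient of a power of $G_j$. So $\operatorname{Ch}(Z')\subseteq L_i^\perp\cap L_j^\perp$. Hence $Z'$ is thin, and therefore trivial. ∎

## 5. The factors

### Reduction to subgroups of the additive group

The next lemma is a version of Buium's construction of differential characters [Bu].

**Lemma 5.1.** *A commutative almost simple group $Q$ of type $\tau\ge1$ has an isogeny onto an almost simple subgroup of $\mathbb G_a(\mathbb U)$.*

*Proof.* Embed $Q$ Zariski densely in a connected commutative algebraic group $H$. Let $Q_s$ be the Zariski closure of the group of $s$-jets of $Q$ in the $s$-th prolongation of $H$. It is a commutative extension of $H$ by an algebraic vector group $V_s$. Since $\tau\ge1$, we have $\dim V_s\to\infty$.

In the category of commutative algebraic groups there is an exact sequence of $\mathbb U$-spaces
$$\operatorname{Hom}(Q_s,\mathbb G_a)\to\operatorname{Hom}(V_s,\mathbb G_a)\to\operatorname{Ext}(H,\mathbb G_a).$$
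The last space is finite-dimensional in characteristic zero [Se, Chapter VII]. So for large $s$ there is a nonzero homomorphism $Q_s\to\mathbb G_a$. By density it induces a nonzero homomorphism $Q\to\mathbb G_a(\mathbb U)$. The kernel is proper, hence thin. ∎

**Lemma 5.2.** *An almost simple vector group $A$ of type $\tau$ with $\mu(A)=1$ has an isogeny onto a field of constants.*

*Proof.* Give $M=M(A)$ the filtration from Björk's theorem, with all weights equal to $1$. The multiplicity $\mu(M)$ is the sum, over the components of $\operatorname{Ch}(M)$, of the degree of the component times the generic length of $\operatorname{gr}M$ along it.

So there is one component, of degree one, and the length is one. This component is a linear space $L^\perp$, and $L$ is closed under the bracket by Gabber's theorem.

The module $\operatorname{gr}M$ embeds in its localization at $(L)$, which has length one. Thus $(L)\operatorname{gr}M=0$, that is, $LF_sM\subseteq F_sM$ for all $s$. Hence $M$ is $L$-finite, and there is a nonzero homomorphism $A\to K_L$. Both groups are almost simple of type $\tau$, so it is an isogeny. ∎

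### Typical dimension at least two

In the next two statements, $A\le\mathbb G_a(\mathbb U)$ is almost simple of type $\tau$, is defined over $k$, and has $\mu(A)\ge2$.

Fix an orderly ranking of the derivatives of the coordinates on $\mathbb U^n$. For $B\le\mathbb U^n$, the reduced Gröbner basis of $\operatorname{Ann}(B)$ is unique. Its coefficients therefore lie in every differential field over which $B$ is defined. Call this tuple of coefficients the *code* of $B$.

**Lemma 5.3.** *If $B\le A^n$ is strongly connected of type $\tau$, then its code $e$ is thin over $k$.*

*Proof.* Write the reduced Gröbner basis as
$$P_j=t_j+\sum_\alpha e_{j\alpha}t_\alpha ,$$
where the $t_j$ are the leading terms and the $t_\alpha$ are standard terms. The standard terms are linearly independent as functions on $B$.

Put $k'=k\langle e\rangle$ and $Y=T(e/k)$. Each $y\in Y$ corresponds to a $k$-derivation $k'\to\mathbb U$ that commutes with $\Delta$ and sends $e$ to $y$. For an operator $P$ over $k'$, let $P^y$ be obtained by applying this derivation to its coefficients. Then $(QP)^y=Q^yP+QP^y$. Consider the bidifferential forms
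$$b_j(y,v)=P_j^y(v)=\sum_\alpha y_{j\alpha}\,t_\alpha(v)\qquad(y\in Y,\ v\in B).$$

We claim that $b_j$ takes its values in $A_j=P_j(A^n)$, a group of type $\le\tau$. This group is the common zero set of the operators $Q\in k'[\Delta]$ that kill it. For such a $Q$, the division algorithm gives
$$QP_j=\sum_l R_lE_l,$$
where the $E_l$ form the reduced Gröbner basis of $\operatorname{Ann}(A^n)$ and $R_l\in k'[\Delta]$. The $E_l$ are defined over $k$, so
$$Q^yP_j+QP_j^y=\sum_lR_l^yE_l .$$
Evaluating at $v\in B$ gives $Q(b_j(y,v))=0$. This proves the claim.

If $b_j(y,v)=0$ for all $j$ and $v$, then $y=0$, by independence of the standard terms. By Noetherianity, finitely many of the maps $b_j(\cdot,v)$ embed $Y$ in a product of groups $A_j$. So $Y$ has type $\le\tau$.

Suppose that $Y$ has type $\tau$, and let $Y_0$ be its strong identity component. Some $b_j$ is nonzero on $Y_0\times B$. By Theorem C there is a nonzero homomorphism $\beta:B\to K_L$, with $K_L$ of type $\tau$. The submodule $D\beta\subseteq M(B)$ is a quotient of $D/DL$, and it has dimension $\tau$ by purity. Hence $\mu(D\beta)=1$.

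On the other hand, $M(A)$ is critical, so each of its subquotients has $\mu$ equal to $0$ or $\mu(A)$. Thus every subquotient of $M(A)^n$ has $\mu$ divisible by $\mu(A)$. But $D\beta$ is such a subquotient and $\mu(A)\ge2$, a contradiction.

So $Y$ is thin, and (T1) finishes the proof. ∎

**Proposition 5.4.** *The group $A$ is modular.*

*Proof.* Let $a\in A^n$. If $a$ is thin over $k$, take $e=a$ and the trivial subgroup.

Otherwise $T(a/k)$ is a subgroup of $A^n$ of type $\tau$. Let $B$ be its strong identity component, so that $\mu(B)=\mu(a/k)$. The code $e_1$ of $B$ lies in $k\langle a\rangle$. It is thin over $k$ by Lemma 5.3.

Put $k_1=k\langle e_1\rangle$. The subgroup $T(a/k_1)\le T(a/k)$ has the same value of $\mu$. So it contains $B$, with thin quotient.

Let $P$ be a linear differential map over $k_1$ with kernel $B$, and put $e_2=P(a)$. By (T2),
$$T(e_2/k_1)\cong T(a/k_1)/B .$$
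So $e_2$ is thin over $k_1$, and $e=(e_1,e_2)$ is thin over $k$.

The coset $a+B=P^{-1}(e_2)$ is defined over $k\langle e\rangle$. The group $T(a/k\langle e\rangle)$ lies in $\ker P=B$ and has the same value of $\mu$ as $B$. By strong connectedness it equals $B$.

By (T1), the Kolchin polynomial of $a$ over $k\langle e\rangle$ is that of the irreducible variety $a+B$. Hence $a$ is generic in $a+B$ [K73, III.5, Proposition 2]. ∎

### Proof of Theorem A(2)

Let $Q$ be almost simple of type $\tau$. If $Q$ is commutative, apply Lemma 5.1, followed by Lemma 5.2 or Proposition 5.4.

If $Q$ is not commutative, then $Q\to Q/Z(Q)$ is an isogeny. Its target is noncommutative and almost simple, and it is linear by part 1. By Cassidy's classification, in the form [CS, Theorem 3.7(1c)], such a group modulo its centre is isomorphic to $H(K)$. Here $H$ is a simple algebraic group over $\mathbb Q$ and $K$ is a field of constants of type $\tau$. So $Q$ has an isogeny onto $H(K)$.

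The three kinds are distinguished by commutativity and typical dimension. ∎

### Proof of Theorem A(3)

**Lemma 5.5.** *If $K_L$ has type $\tau$, then every almost simple subquotient $Q$ of $\mathrm{GL}_n(K_L)$ of type $\tau$ is simple or additive over $K_L$.*

*Proof.* Suppose that $Q$ is noncommutative. It has an isogeny onto some $H(K_{L'})$, and
$$(L')^\perp=\operatorname{Ch}(H(K_{L'}))\subseteq L^\perp .$$
Both spaces have dimension $\tau$, so $L'=L$.

Suppose that $Q$ is commutative. It has an isogeny onto an almost simple $A\le\mathbb G_a(\mathbb U)$. Passing to Lie algebras shows that $A$ is a subquotient of $K_L^{n^2}$. So $M(A)$ is $L$-finite, and there is a nonzero homomorphism $A\to K_L$. It is an isogeny. ∎

If $G$ is commutative, then $Z^\flat=G$ and there is nothing to prove. Otherwise, Jordan–Hölder series of the $G_i$ combine to give one for $G/Z$. By Lemma 5.5, its factors are simple or additive over the $K_i$.

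The map $G/Z^\flat\to G/Z$ is an isogeny. So $G/Z^\flat$ has the same factors up to isogeny [CS, Corollary 2.29].

Pull a Jordan–Hölder series of $G/Z^\flat$ back to $G$. The preimage of each nontrivial term is strongly connected: its strong identity component contains $Z^\flat$ and maps onto that term. Appending a Jordan–Hölder series of $Z^\flat$ gives the required series. The last assertion follows from the uniqueness part of the Cassidy–Singer theorem. ∎

## 6. Regular types

We use three standard facts [Hr; P96, Chapter 7].

* Forking defines a pregeometry on the realizations of a regular type.
* Nonorthogonality is an equivalence relation on regular types, and it preserves local modularity.
* A pregeometry is modular if, for all nonempty closed sets $X,Y$ and all $a\in\operatorname{cl}(X\cup Y)$, there are $c\in X$ and $c'\in Y$ with $a\in\operatorname{cl}(c,c')$.

**Proposition 6.1.** *Let $A\le\mathbb G_a(\mathbb U)$ be almost simple of type $\tau\ge1$, defined over an algebraically closed $k$. Its generic type $p$ over $k$ is regular. If $\mu(A)\ge2$, the pregeometry of $p$ is modular.*

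*Proof.* Let $k'\supseteq k$ and $a\in A$. The subgroup $T(a/k')\le A$ is either thin or equal to $A$. By (T1), $a$ is either thin or generic over $k'$. So the forking extensions of $p$ are exactly its thin extensions.

Adjoining a thin tuple to the base does not change $\mu$, so it preserves genericity. Hence $p$ is orthogonal to its forking extensions, that is, $p$ is regular. Moreover, a realization of $p$ lies in $\operatorname{cl}(X)$ exactly when it is thin over $k\langle X\rangle$.

Assume $\mu(A)\ge2$. Let $X,Y$ be nonempty closed sets, and let $a_0\in\operatorname{cl}(X\cup Y)$. Choose finite tuples $x$ from $X$ and $y$ from $Y$ such that $(x,y)$ is independent and $a_0\in\operatorname{cl}(x,y)$. Let $n$ be the length of $(x,y)$, and put $a=(a_0,x,y)$. Then
$$\mu(a/k)=\mu(x,y/k)=n\mu(A).$$

By Proposition 5.4, there is a tuple $e$, thin over $k$, such that $a$ is generic over $k\langle e\rangle$ in a $k\langle e\rangle$-definable coset $a+B$. Here $B\le A^{1+n}$ and $\mu(B)=n\mu(A)$.

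The projection of this coset to $A^n$ contains $(x,y)$, and $\mu(x,y/k\langle e\rangle)=n\mu(A)$. Since $A^n$ is strongly connected, the projection $B\to A^n$ is onto. Its kernel $B'$ is thin.

Choose $c\in A$ with $(c,x,0)\in B$, and put $c'=a_0-c$. Then $(c',0,y)\in a+B$.

The element $c$ lies in a coset of $B'$ defined over $k\langle e,x\rangle$. It is therefore thin over $k\langle e,x\rangle$, and hence over $k\langle x\rangle$. Likewise $c'$ is thin over $k\langle y\rangle$.

Thus $c$ is either thin over $k$, or realizes $p$ and lies in $X$. Similarly, $c'$ is either thin over $k$ or lies in $Y$. Since $a_0=c+c'$, the element $a_0$ lies in the closure of those of $c,c'$ that realize $p$. This proves modularity. ∎

**Proof of Theorem B.** Let $q$ be regular and not locally modular. By [MPS, Theorem 3.17], there is a subgroup $B\le\mathbb G_a(\mathbb U)$ whose generic type is regular and nonorthogonal to $q$.

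Choose a nonzero cyclic submodule $Df\subseteq M(B)$ for which the pair (dimension, multiplicity) is lexicographically minimal. Every nonzero submodule of $Df$ has the same pair, so $Df$ is critical. Thus $A=f(B)\le\mathbb G_a(\mathbb U)$ is almost simple.

If $A$ has type $0$, it is a line over $C$. Otherwise Proposition 6.1 applies. In both cases the generic type $p$ of $A$ is regular. It is a nonalgebraic image of the generic type of $B$, so it is nonorthogonal to that type, and hence to $q$. In particular $p$ is not locally modular.

If $A$ has type $0$, then $A\cong C$ and we are done. Otherwise Proposition 6.1 forces $A$ to have typical dimension $1$. By Lemma 5.2, $A$ maps onto a field of constants $K$. The generic type of $K$ is regular and is an image of $p$. So it is nonorthogonal to $q$. ∎

## 7. Examples

**Modular factors exist in every intermediate type.** Let $1\le\tau<m$ and $d\ge2$. Put
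$$A_{\tau,d}=\{y:\ \delta_{\tau+1}y=\delta_1^dy,\ \ \delta_jy=0\text{ for }j>\tau+1\}.$$
For the order filtration its graded module is $S/(\xi_1^d,\xi_{\tau+2},\dots,\xi_m)$. So it has type $\tau$ and typical dimension $d$.

If $\delta_{\tau+1}$ is given weight $d+1$ and the other derivations weight $1$, the graded module is the domain $\mathbb U[\xi_1,\dots,\xi_\tau]$. So the module is critical and $A_{\tau,d}$ is almost simple. By Proposition 5.4 it is modular. The case $m=2$, $\tau=1$, $d=2$ is the heat equation studied by Süer.

**Fields are not modular.** Let $K$ be a field of constants of type $\tau$, and take $a=(x,y,xy)$ with $(x,y)$ generic in $K^2$. Modularity would give a coset with $\mu=2$ inside the graph of multiplication. This coset would project onto $K^2$, so multiplication would be affine, which is false. Thus an almost simple subgroup of $\mathbb G_a(\mathbb U)$ that is a field fails the property that holds in every typical dimension $\ge2$.

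**Connectedness does not suffice in Theorem A(1).** The group $A_{\tau,d}\rtimes C^\times$ is connected of type $\tau$ and has trivial centre. By Lemma 5.5, its subgroup $A_{\tau,d}$ has no nontrivial homomorphism to $\mathrm{GL}_n(K)$ for any field of constants $K$ of type $\tau$.
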